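\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
 \newtheorem{thm}{Theorem}[section]
 \newtheorem{cor}[thm]{Corollary}
 \newtheorem{lem}[thm]{Lemma}
 \newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
 \newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
 \newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\re}{Re}
\def\p{\partial}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\la{\langle}
\def\ra{\rangle}
\def\ii{\sqrt{-1}}
\begin{document}
\title[Integrable systems with periodic potentials]
{Completely integrable systems with periodic potentials
and affine root systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine, in every dimension, all completely integrable Hamiltonians
$\xi^2+R(x)$ whose potential is a convergent Fourier series with complex
coefficients. We do the same for Schr\"odinger operators without resonant
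poles. Nothing is assumed about the form of $R$ or about the orders and
symbols of the integrals. The irreducible systems are indexed by finite or
affine Dynkin diagrams with a marked set of nodes.
\end{abstract}
\maketitle

\section{Introduction}
Let $\Lambda$ be a lattice in the Euclidean space $V=\mathbb R^n$ and put
$e^\mu=e^{\la\mu,x\ra}$ for $x\in V_\C$. We consider the Schr\"odinger
operator and the Hamiltonian
\begin{equation}\label{eq:P}
 P=\sum_{j=1}^n\frac{\p^2}{\p x_j^2}+R(x),\qquad
 P=\sum_{j=1}^n\xi_j^2+R(x),\qquad
 R=\sum_{\mu\in\Lambda}c_\mu e^\mu\quad(c_\mu\in\C),
\end{equation}
and speak of the \emph{quantum} and the \emph{classical} case. The series is
assumed to converge absolutely for $\re x$ in some open set. An
\emph{integral} is a differential operator, or a polynomial in $\xi$, which
commutes with $P$ and whose coefficients are series of the same kind. We call
$P$ \emph{completely integrable} if it has $n$ commuting and algebraically
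independent integrals $P_1=P,P_2,\dots,P_n$.

This class contains the Sutherland and Heckman--Opdam systems
(cf.~\cite{OP}, \cite{HO}), the open and closed Toda chains
(cf.~\cite{Bo}), their versions with boundary terms (cf.~\cite{O2}) and the
elliptic Calogero--Moser and Inozemtsev systems (cf.~\cite{I1},
\cite{EFMV}). All of them are built from root systems. We ask whether
integrability alone forces this.

The known classifications prescribe part of the answer. In \cite{OS} and
\cite{OO} the system is invariant under a classical Weyl group. Oshima
\cite{O1} drops the invariance. He assumes that $R$ is a sum of functions of
the roots of $B_n$, that it is meromorphic at an infinite point, and that some
integral has the symbol $\sum\xi_j^4$; see also \cite{Oc}, \cite{O2} and
\cite{O3}. Taniguchi \cite{Ta} starts from inverse square singularities along
hyperplanes. In the classical case Kozlov and Treshchev \cite{KT} treat finite
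sums of exponentials (cf.~\cite{AvM}), and \cite{KKT} studies nearest
neighbour interactions.

We remove all such assumptions. Call $R$ \emph{irreducible} if the vectors
$\mu\ne0$ with $c_\mu\ne0$ span $V$ and do not split into two mutually
orthogonal sets. For $n\ge2$ we prove that the irreducible completely
integrable potentials are, up to an additive constant, exactly the functions
\begin{equation}\label{eq:R}
 R=\sum_{\beta\in\Sigma_J^+}
   \Bigl(\frac{A_\beta}{\sinh^2(\beta/2)}
        +\frac{B_\beta}{\sinh^2(\beta/4)}\Bigr)
  +\sum_{i\in I\setminus J}\ \sum_{\beta\in W_J\beta_i}
   \bigl(A_ie^{\beta}+B_ie^{\beta/2}\bigr).
\end{equation}
Here $(\beta_i)_{i\in I}$ is a simple system of a finite or affine root
system, $J\subset I$ is a union of conjugacy classes of nodes, and
$\Sigma_J^+$ and $W_J$ are the positive roots and the Weyl group of $J$. The
precise statement is Theorem~\ref{thm:main}, which is our main result.

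In the classical case the statement is unconditional. In the quantum case one
exception is necessary. We call $P$ \emph{resonant} if it is a Schr\"odinger
operator and $R$ has, on the boundary of its domain of convergence, a pole with
the principal part
\[
 -m(m+1)\bigl(\la\alpha,x\ra-t_0\bigr)^{-2},\qquad
 \alpha\in V,\quad|\alpha|=1,\quad m\in\Z_{>0}.
\]
The deformed root systems of \cite{CFV} give resonant completely integrable
operators which are not of the form \eqref{eq:R}. We do not classify resonant
operators, and we do not treat non-periodic potentials.

The expansion of the integrals and the use of extreme exponents go back to
Poincar\'e and to \cite{KT}. Symmetry about a pole was observed, under the
assumptions of those papers, in \cite{Oc} and \cite{Ta}. Our use of iterated
commutators at a pole is close to \cite{DG}. That the listed potentials are
integrable is deduced from \cite{EFMV} by the limit procedure of \cite{I2}
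(cf.~\cite{DP}, \cite{O2}).

In \S\ref{sec:F} the problem is reduced to two variables.

In \S\ref{sec:pole} we show that the singularities of $R$ are double poles
along mirrors of a reflection group.

In \S\ref{sec:exp} the entire part of $R$ is determined.

In \S\ref{sec:class} these results are combined into the classification.

\section{Fourier expansion of the integrals}\label{sec:F}
We represent operators by their Weyl symbols, so that $P=\xi^2+R$ in both
cases. Put $\hbar=1$ in the quantum case and $\hbar=0$ in the classical case.
Let $\star$ be the Moyal product and
$\{a,b\}=(a\star b-b\star a)/\hbar$, which is the Poisson bracket when
$\hbar=0$. Writing $\p_\nu$ for the derivative in $\xi$ along $\nu$, we have
\[
 \{\xi^2,a\}=2\la\xi,\p_x\ra a,\qquad
 \{a,e^\nu\}=e^\nu\bigl(\p_\nu+\tfrac{\hbar^2}{24}\p_\nu^3+\cdots\bigr)a .
\]
The even and odd parts in $\xi$ of an integral are integrals. So it suffices
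to consider integrals $Q=Q_0+Q_1+\cdots$ in which
$Q_j=\sum_\mu Q_{j,\mu}(\xi)e^\mu$ is homogeneous of degree $N-2j$. The
equation $\{P,Q\}=0$ reads
\begin{equation}\label{eq:rec}
 2\la\mu,\xi\ra Q_{j,\mu}=\sum_\nu c_\nu\bigl(\p_\nu Q_{j-1,\mu-\nu}
   +\tfrac{\hbar^2}{24}\p_\nu^3Q_{j-2,\mu-\nu}+\cdots\bigr).
\end{equation}

The \emph{exponents} of a series $a=\sum a_\mu e^\mu$ are the $\mu\ne0$ with
$a_\mu\ne0$. The \emph{size} of a term at $y\in V$ is
$|a_\mu|e^{\la\mu,y\ra}$, and $\|a\|_y$ is the sum of the sizes. Let $\Omega$
be the interior of $\{y;\,\|R\|_y<\infty\}$, and let $\mathcal C_N$ be the
space of integrals of order at most $N$. Constant terms of $R$ will be
ignored.

\begin{lem}\label{lem:basic}
{\rm i)} The principal symbol of an integral is independent of $x$. An
integral is holomorphic for $\re x\in\Omega$, its exponents lie in the group
generated by those of $R$, and it is determined by its Fourier coefficient at
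$\mu=0$. If $R_T\to R$ locally uniformly, and integrals of $\xi^2+R_T$ of
bounded order have convergent coefficients at $\mu=0$, then they converge to an
integral of $P$.

{\rm ii)} If $P$ is completely integrable, then for some $c>0$
\begin{equation}\label{eq:growth}
 \dim\mathcal C_N\ge cN^n\qquad\text{for all }N.
\end{equation}
If \eqref{eq:growth} holds, there are $n$ algebraically independent principal
symbols of integrals, and the exponents of $R$ lie on finitely many lines.

{\rm iii)} Let $\Pi\subset V$ be a subspace spanned by exponents of $R$. If
$R$ satisfies \eqref{eq:growth}, so does $R_\Pi=\sum_{\mu\in\Pi}c_\mu e^\mu$
on $\Pi$, with $n$ replaced by $\dim\Pi$.
\end{lem}
\begin{proof}
i) On polynomials of bounded degree, division by $\la\mu,\xi\ra$ has norm
$O(1/|\mu|)$. All the claims follow from \eqref{eq:rec} by induction on $j$.

ii) The monomials in $P_1,\dots,P_n$ are linearly independent, which gives
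\eqref{eq:growth}. The lexicographically leading monomials of the principal
symbols of $\mathcal C_N$ are $\dim\mathcal C_N$ in number. So under
\eqref{eq:growth} their multidegrees span $\mathbb R^n$, and we obtain
algebraically independent symbols $f_1,\dots,f_n$. If $\mu$ is an exponent,
\eqref{eq:rec} for $j=1$ shows that $\p_\mu f_i=0$ on $\mu^\perp$. Hence
$\la\mu,\xi\ra$ divides the Jacobian of $f_1,\dots,f_n$.

iii) Let $\eta$ be the component of $\xi$ in $\Pi^\perp$, and let $Q'$ be the
part of an integral of highest degree $d$ in $\eta$. The terms of degree $d+1$
in \eqref{eq:rec} show that the exponents of $Q'$ lie in $\Pi$. The terms of
degree $d$ with $\mu\in\Pi$ show that $Q'$ commutes with
$\xi_\Pi^2+R_\Pi$. Therefore
$\dim\mathcal C_N\le\dim\C[\eta]_{\le N}\cdot\dim\mathcal C^\Pi_N$, where
$\mathcal C_N^\Pi$ refers to $R_\Pi$.
\end{proof}

By iii), $P$ is completely integrable only if each of its irreducible
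orthogonal summands satisfies \eqref{eq:growth}. A summand in one variable is
arbitrary. \emph{Until the end of \S\ref{sec:exp} we assume that $n\ge2$ and
that $R$ is irreducible and satisfies \eqref{eq:growth}.} Then
\[
 R=\sum_\alpha u_\alpha(\la\alpha,x\ra),
\]
a finite sum over pairwise non-parallel unit vectors. The set $\Omega$ is a
convex polyhedron, and we call its facets \emph{walls}.

Two vectors are \emph{oblique} if they are neither parallel nor orthogonal. An
\emph{oblique plane} is a plane $\Pi$ spanned by two oblique exponents. Every
$\alpha$ lies in such a plane. By Lemma~\ref{lem:basic}~iii), $\xi^2+R_\Pi$
has an integral $Q$ whose principal symbol $f$ is not a function of $\xi^2$.
Given $\alpha\in\Pi$, we take orthonormal coordinates $t=\la\alpha,x\ra$ and
$s$ on $\Pi$ and write
\[
 R_\Pi=u(t)+r(t,s),\qquad u=u_\alpha=U',\qquad
 r=\sum_{\kappa\ne0}r_\kappa(t)e^{\kappa s}.
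\]
The \emph{frequencies} $\kappa$ run over a discrete group, each $r_\kappa$ is
a finite sum of exponentials, and some $r_\kappa$ is not constant. With
$f_t=\p f/\p\xi_t$ and $f_s=\p f/\p\xi_s$ we have
\[
 \hat f:=\xi_tf_s-\xi_sf_t\ne0 .
\]
Let $\mathcal L$ be the union of the finitely many lines $\mathbb R\mu$ such
that $\hat f$ vanishes on $\mu^\perp$. It contains the exponents of $R_\Pi$.

\begin{lem}\label{lem:second}
Take $U$ without constant term, and let $\pi$ delete the terms with exponents
in $\mathcal L$. Then
\begin{equation}\label{eq:second}
 \bigl\|\pi(r_\kappa'Ue^{\kappa s})\bigr\|_y\le C\kappa^2\|r\|_y^2
\end{equation}
with $C$ independent of $\kappa$ and $y$.
\end{lem}
\begin{proof}
We have $Q_{1,\nu}=c_\nu\p_\nu f/2\la\nu,\xi\ra$. Let $\mu\notin\mathcal L$
and evaluate \eqref{eq:rec} for $j=2$ at $\xi\in\mu^\perp$. If
$\nu+\nu'=\mu$, then $\la\nu',\xi\ra=-\la\nu,\xi\ra$ and
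\[
 \p_{\nu'}\frac{\p_\nu f}{\la\nu,\xi\ra}
 +\p_{\nu}\frac{\p_{\nu'}f}{\la\nu',\xi\ra}
 =-\frac{\la\nu,\nu'\ra}{\la\nu,\xi\ra^2}\,\p_\mu f .
\]
Since $\p_\mu f\ne0$ there, we get
$\sum_{\nu+\nu'=\mu}c_\nu c_{\nu'}\la\nu,\nu'\ra\det(\nu,\nu')^{-2}=0$. For
$\mu$ of frequency $\kappa$, the pairs with one member parallel to $\alpha$
contribute twice the coefficient of $e^\mu$ in
$\kappa^{-2}r_\kappa'Ue^{\kappa s}$. For the other pairs
$\la\nu,\nu'\ra\det(\nu,\nu')^{-2}$ is bounded.
\end{proof}

\section{Poles}\label{sec:pole}
A wall of $\Omega$ has the form $\la\alpha,y\ra=\text{const}$, and $u_\alpha$
has a singular point on the corresponding line $\re t=\text{const}$.

\begin{prop}\label{prop:pole}
Every such singular point $t_0$ is a pole, and
$u_\alpha=-g(t-t_0)^{-2}+O(1)$ with $g\ne0$. Unless $\hbar=1$ and $g=m(m+1)$
with $m\in\Z_{>0}$, both $u_\alpha$ and $R-u_\alpha$ are even functions of
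$t-t_0$.
\end{prop}
\begin{proof}
It suffices to treat $R_\Pi$ for each oblique plane $\Pi\ni\alpha$. We may
assume that $t_0=0$ and that $t<0$ on $\Omega$. Consider functions which are
periodic in $s$ and holomorphic for $|t|<\epsilon$, $\re t<0$ and $\re s$ near
the value at a generic point of the wall. Call such a function \emph{regular}
if it extends holomorphically to $|t|<\epsilon$. Thus $r$ is regular. We use
formal symbols, that is, descending series of homogeneous elements of
$\C[\xi_t^{\pm1},\xi_s]$ with such coefficients.

{\bf Step 1}: \emph{Removal of $u$.}
Put $L=\xi_t^2+u$. Choosing primitives successively, we find
$X_j=x_j(t)\xi_t^{1-2j}$ with $x_1=U/2$ such that
\[
 \Phi=\cdots\exp\{X_2,\cdot\}\exp\{X_1,\cdot\}
\]
maps $L$ to $\xi_t^2$. It is an automorphism for $\star$ and for the bracket.
Write
\[
 \Phi(P)=\xi^2+\Phi(r)=\xi^2+\sum_{j\ge1}p_j(t,s)\xi_t^{2-2j},\qquad
 \Phi(Q)=f+\sum_{j\ge1}q_j,
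\]
where $q_j$ has degree $N-2j$. The $p_j$ have mean zero in $s$, and
\[
 p_1=r,\qquad p_2=-\tfrac12U\p_tr.
\]

We claim that all $p_j$ and $q_j$ are regular. If this holds for the indices
less than $j$, then $\{\Phi(P),\Phi(Q)\}=0$ gives, modulo regular terms,
\begin{equation}\label{eq:hom}
 2(\xi_t\p_t+\xi_s\p_s)q_j\equiv\xi_t^{2-2j}(f_t\p_t+f_s\p_s)p_j .
\end{equation}
Take the coefficient of $e^{\kappa s}$ and put $\xi_t=1$. The congruence is
polynomial in $\xi_s$, so we may substitute the operator $-\p_t/\kappa$ for
$\xi_s$. This shows that $\hat f(1,-\p_t/\kappa)p_{j,\kappa}$ is regular. The
operator is non-zero and has constant coefficients, so $p_{j,\kappa}$ is
regular.

For $j=2$ this says that $Ur_\kappa'$ is regular, whence $U$ is meromorphic at
$0$. After shrinking $\epsilon$, each $p_j$ is a polynomial in $t^{-1}$ and
$\log t$ with regular coefficients. It is therefore regular as soon as all
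$p_{j,\kappa}$ are. Now the right side of \eqref{eq:hom} is regular. The mean
of $q_j$ in $s$ then has a regular $t$-derivative, and the rest of $q_j$ is
regular by descending induction on the powers of $\xi_s$. This proves the
claim.

{\bf Step 2}: \emph{An algebra of functions.}
We now have $u=-gt^{-k}+\cdots$ with $g\ne0$, $k\ge2$ and no residue. Let
$\mathcal E$ be the set of $a\in\C((t))$ such that all coefficients of
$\Phi(a)$ lie in $\C[[t]]$. It is a $t$-adically closed subalgebra of
$\C[[t]]$ which contains every $r_\kappa$. We have
\begin{align*}
 \{\{L,a\},b\}&=2a'b',\\
 2(L\star a''+a''\star L)-\{L,\{L,a\}\}
   &=\hbar^2a''''+4ua''+2u'a'=:T(a).
\end{align*}
Since $\Phi(L)=\xi_t^2$, it follows that
\begin{equation}\label{eq:closed}
 a,b\in\mathcal E\ \Rightarrow\ a'b'\in\mathcal E,\qquad
 a,a''\in\mathcal E\ \Rightarrow\ T(a)\in\mathcal E .
\end{equation}

As $\mathcal E\ne\C$, its normalization is $\C[[w]]$ for a series $w$ of some
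order $d\ge1$, and $\mathcal E\supset w^e\C[[w]]$ for large $e$. By
\eqref{eq:closed} we have $w'^2\in\C((w))$. So $d$ divides $2d-2$, and $d=1$
or $2$.

If $d=2$, then $w$ solves an equation $w''=\varphi(w)$ with $w(0)=w'(0)=0$.
Hence $w$ is even, and so is every $r_\kappa$. For $a=t^M$ with $M$ large and
even, $T(a)=\hbar^2a''''+2(ua'^2)'/a'$ is even. Hence $u$ is even too.

{\bf Step 3}: \emph{$k=2$.}
Let $e\ge0$ be the least multiple of $d$ with
$t^e\C[[t^d]]\subset\mathcal E$. Suppose $k\ge3$ and put $M=e-d+k+2$, which is
a multiple of $d$. Then $t^M,t^{M-2}\in\mathcal E$, and
\[
 T(t^M)=-2gM(2M-2-k)\,t^{e-d}+\cdots,\qquad 2M-2-k>0 .
\]
So $\mathcal E$ contains an element of order $e-d$. This contradicts the
choice of $e$ if $e>0$, and the inclusion $\mathcal E\subset\C[[t]]$ if $e=0$.

{\bf Step 4}: \emph{$d=1$ implies resonance.}
Give $t^a(\log t)^b\xi_t^c$ the weight $a-c$, and choose the primitives in
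Step~1 without constant terms. Then each $X_j$ has weight $\ge0$, and the parts
of weight $0$ define the automorphism which belongs to $u_0=-gt^{-2}$. If
$d=1$, taking the part of lowest weight in $\Phi(t^M)$ shows that the algebra
$\mathcal E$ of $u_0$ contains $t^M$ for all large $M$. For $u_0$ we have
\[
 T(t^M)=M(M-2)\bigl(\hbar^2(M-1)(M-3)-4g\bigr)t^{M-4}.
\]
Descending through the odd $M$ by \eqref{eq:closed}, we would reach $t^{-1}$
unless the last factor vanishes for some $M=2m+3$ with $m\in\Z_{\ge0}$. Thus
$g=\hbar^2m(m+1)$, and $g\ne0$ gives $\hbar=1$ and $m>0$.
\end{proof}

For an affine function $\beta$ on $V_\C$ with real gradient we use the same
letter for the gradient inside inner products, and we put
$\beta^\vee=2\beta/\la\beta,\beta\ra\in V$. The reflection in $\beta=0$ is
$x\mapsto x-\beta(x)\beta^\vee$. Given a family $(\beta_j)_{j\in J}$, let
$W_J$ be the group generated by these reflections. Let $\Sigma_J^+$ be the set
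of those $w\beta_j$ $(w\in W_J)$ which are non-negative combinations of the
$\beta_j$.

\begin{prop}\label{prop:global}
Suppose $P$ is not resonant. Then $R$ is meromorphic on $V_\C$, and there are
affine functions $\beta_j$ $(j\in J)$ with real gradients which have the
following properties.

{\rm i)} $\Omega=\{y;\,\re\beta_j(y)<0\ (j\in J)\}$, and
$\la\beta_k,\beta_j^\vee\ra\in\Z_{\le0}$ for $j\ne k$.

{\rm ii)} $R$ is invariant under $W_J$ and under the translations by
$2\pi\ii\beta_j^\vee$.

{\rm iii)} $R=S+E$, where $E$ is entire and $S$ is the first sum in
\eqref{eq:R}, with $W_J$-invariant coefficients. The poles of $R$ over the
$j$-th wall are exactly the hyperplanes $\beta_j\in2\pi\ii\Z$.

{\rm iv)} If $W_J$ is infinite, the $\beta_j$ form a connected affine diagram,
their gradients span $V$, and $E$ is constant.
\end{prop}
\begin{proof}
Let $G$ be the group generated by the reflections in the poles over the walls,
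and let $\bar G$ be the induced group acting on $\re x$. By
Proposition~\ref{prop:pole} and the uniqueness of Fourier expansions, $G$
permutes the functions $u_\alpha(\la\alpha,x\ra)$. So it permutes their maximal
strips of meromorphy. The intersection of these strips is a tube over a convex
$\bar G$-invariant set $\Omega'\supset\Omega$.

A $\bar G$-conjugate of the hyperplane of a wall carries a pole of some
$u_\alpha$, so it does not meet $\Omega$. These conjugates have finitely many
directions and are stable under their own reflections. In each direction they
form a single hyperplane, an arithmetic progression or a dense set, and the last
case has just been excluded. Hence $\bar G$ is a discrete reflection group with
the chamber $\Omega$. The images of $\Omega$ are dense, so $\Omega'=V$. Every
pole of $R$ is then $G$-conjugate to a pole over a wall.

The poles of $u_\alpha$ over the $j$-th wall form a discrete periodic set which
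is symmetric about each of its points. So they are given by
$\beta_j\in2\pi\ii\Z$ for a suitable $\beta_j$ with $\re\beta_j<0$ on
$\Omega$. Two consecutive reflections compose to the translation by
$2\pi\ii\beta_j^\vee$, which gives ii). This translation adds $4\pi\ii$ to
$\beta_j$, so the coefficient $g$ at $\beta_j=2\pi\ii l$ depends only on the
parity of $l$. It also preserves the poles over the $k$-th wall, so
$\la\beta_k,\beta_j^\vee\ra\in\Z$. These numbers are $\le0$ for $j\ne k$
because $\Omega$ is a chamber.

Thus i) holds, and each component of the diagram of the $\beta_j$ is of finite
or affine type \cite[Chapter~4]{K}. We can choose $A_\beta$ and $B_\beta$ so
that $S$ has the same principal parts as $R$. This gives iii).

If $W_J$ is infinite, some $u_\alpha$ has poles with different real parts. Then
$R$ has a period $\omega\alpha$ with $\re\omega\ne0$. For every $\alpha'$
oblique to $\alpha$, the derivative of $u_{\alpha'}$ is then a non-constant
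elliptic function, so $u_{\alpha'}$ also has such poles. By irreducibility this
holds for all directions. So every direction is conjugate to the gradient of
some $\beta_j$, and the diagram is connected, spanning and affine. The entire
function $E$ is then periodic under a lattice of rank $2n$.
\end{proof}

\section{Exponential terms}\label{sec:exp}
In this section $P$ is not resonant and $W_J$ is finite. After a translation
the $\beta_j$ are linear and $\Omega$ is a cone. The function $E$ is a
$W_J$-invariant Fourier series with exponents on finitely many lines. A
\emph{ray} is a unit vector $\alpha$ of which some exponent of $E$ is a positive
multiple.

When we study a ray $\alpha$, we expand $R$ over a chamber $w\Omega$ whose
closure contains $\alpha$. Since $R$ is $W_J$-invariant, \S\ref{sec:F} applies
to this expansion. In it,
\begin{equation}\label{eq:tail}
 \la\nu,\alpha\ra\le0\qquad\text{for every exponent $\nu$ of }S .
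\end{equation}

We first examine a model problem in an oblique plane containing $\alpha$. Let
$\mu$ be a positive multiple of $\alpha$ and put
\[
 L_0=\xi_t^2+e^\mu,\qquad P^0=L_0+\xi_s^2,\qquad z=e^{-\mu/2}.
\]
Let $\mathcal S_0$ be the span of the monomials
$e^{\ell\mu}\xi_t^i\xi_s^jh(s)$ with $\ell\in\mathbb R$ and $h$ periodic. We
give such a monomial the \emph{degree} $\ell+(i+j)/2$. Let $\mathcal B_0$ be
the span of the elements $L_0^i\xi_s^jh(s)$. In the next lemma the bracket is
the Poisson bracket.

\begin{lem}\label{lem:model}
{\rm i)} If $Y\in\mathcal S_0$ and $\{P^0,Y\}\in\mathcal B_0$, then
$Y\in\mathcal B_0$. If $\{P^0,Y\}=0$, then $Y\in\C[L_0,\xi_s]$.

{\rm ii)} Let $Q^0=F(L_0,\xi_s)$ be homogeneous with the principal symbol $f$.
Let $\kappa\ne0$ and $a=z^k$ with $k\in\mathbb R$. If
\begin{equation}\label{eq:lin}
 \{P^0,Y\}+\{ae^{\kappa s},Q^0\}\in\mathcal B_0
\end{equation}
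for some $Y\in\mathcal S_0$, then $k\in\Z_{\ge0}$.

{\rm iii)} Let $k\in\Z_{>0}$, $\epsilon>0$ and $2\epsilon\notin\Z$. Suppose
that \eqref{eq:lin} is solvable over $\C[\sigma]/(\sigma^2)$ when $L_0$ is
replaced throughout by $L_0+\sigma bz^{2\epsilon-2}$ and
$a=a_0z^k+\sigma a_1z^{k+2\epsilon}$. Then $a_1=a_0b=0$.
\end{lem}
\begin{proof}
Put $D=\{L_0,\cdot\}$, so that $\{P^0,\cdot\}=D+2\xi_s\p_s$.

i) The part of $Y$ with mean zero in $s$ lies in $\mathcal B_0$ by descending
induction on the powers of $\xi_s$. So we may assume that $Y$ is homogeneous
and involves only $t$ and $\xi_t$, say $Y=e^{\ell\mu}\xi_t^i+{}$ terms of lower
order. The coefficient of $\xi_t^{i+1}$ in $DY$ is
$2\ell|\mu|e^{\ell\mu}$, while $DY$ is a constant multiple of a power of
$L_0$. Hence $\ell=0$ and $DY=0$. This equation identifies $Y$ with the
expansion of $L_0^{i/2}$ in powers of $\xi_t^{-1}$, so $i$ is even. The second
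claim follows from the first.

ii) Let $F_1$ and $F_2$ be the partial derivatives of $F$. The coefficient of
$e^{\kappa s}$ in \eqref{eq:lin} is
\[
 (D+2\kappa\xi_s)Y_\kappa\equiv(F_1D+\kappa F_2)a
 \pmod{\C[L_0,\xi_s]}.
\]
Substituting the operator $-D/2\kappa$ for $\xi_s$, we get
\[
 H(L_0,-D/2\kappa)\,a\in\C[L_0],\qquad H=F_2-2\xi_sF_1 .
\]
Here $H\ne0$, because $\xi_tH(\xi_t^2,\xi_s)=\hat f$. So on a trajectory of
$L_0$ with generic energy $\lambda$, the function $a$ satisfies a linear
differential equation in the time with constant coefficients and constant right
side. It is therefore an entire function of the time. After rescaling the time
we have $\dot z^2=\lambda z^2-1$, so $z$ is a hyperbolic cosine. Since $z$ has
simple zeros, $k\in\Z_{\ge0}$.

iii) The trajectory of energy $\lambda$ is now $z+\sigma\zeta$ with
\[
 \ddot\zeta-\lambda\zeta=-b\epsilon z^{p-2},\qquad p=1+2\epsilon .
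\]
The argument of ii) shows that $ka_0z^{k-1}\zeta+a_1z^{k-1+p}$ is entire.
Thus $ka_0\zeta+a_1z^p$ is meromorphic. Applying the operator
$d^2/d\tau^2-\lambda$, where $\tau$ is the time, we see that
\[
 z^{p-2}\bigl(a_1(p^2-1)\lambda z^2-a_1p(p-1)-ka_0b\epsilon\bigr)
\]
is meromorphic. Since $p\notin\Z$, the second factor vanishes identically.
\end{proof}

\begin{prop}\label{prop:finite}
The series $E$ has only finitely many terms.
\end{prop}
\begin{proof}
Suppose not, and take an oblique plane $\Pi$ which contains infinitely many
exponents of $E$. Write $E=\sum d_\mu e^\mu$ and put
\[
 \phi(\rho)=\max_{\text{rays }\alpha\in\Pi}\
   \log\sum_{k>0}|d_{k\alpha}|e^{k\rho}.
\]
Then $\phi$ is convex and $\phi(\rho)/\rho\to\infty$. For each ray
$\alpha\in\Pi$ fix $y_*\perp\alpha$ such that $y_*+\rho\alpha$ lies in the
chosen chamber for large $\rho$. We write $\|\cdot\|_\rho$ for the norm at this
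point. By \eqref{eq:tail}, the contribution of $S$ and of each of its
derivatives to these norms stays bounded. So does the contribution of the
exponents of $E$ which are not acute to $\alpha$.

{\bf Step 1}: \emph{$\phi$ grows at most polynomially.}
Let $\rho$ be large, let $\alpha$ attain the maximum and put $h=\phi(\rho)$.
Since there are finitely many rays, there is a constant $c<1$ with
\begin{equation}\label{eq:upper}
 \log\|u\|_\rho=h+O(1),\qquad
 \log\|r\|_{\rho+1}\le\phi(c\rho)+O(1)\le ch+O(1).
\end{equation}
Apply \eqref{eq:second} with a fixed $\kappa$ such that $r_\kappa'\ne0$. One
term of $r_\kappa'$ dominates for large $\rho$, and $\pi$ deletes finitely many
fixed terms. Hence $\|U\|_{\rho+1}\le e^{C\rho}(1+\|r\|_{\rho+1}^2)$. Since
$\|u\|_\rho\le C\|U\|_{\rho+1}+C$, we obtain for large $\rho$
\begin{equation}\label{eq:lower}
 \log\|r\|_{\rho+1}\ge h/3 .
\end{equation}
So $\phi(\rho)\le4\phi(c\rho)$ for all large $\rho$, and therefore
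$\phi(4\rho)\le Ch$.

It follows that for a constant $K$ the exponents of $E$ with $|\nu|>Kh/\rho$
contribute $O(1)$ to the norms on $[\rho,2\rho]$, and the same holds for each
derivative. The other exponents of $E$ are $O(h)$ in number. Counting terms and
differentiating thus cost only factors $e^{o(h)}$, and we write $\lesssim$ for
inequalities up to such a factor. From now on $\rho\to\infty$ along a sequence
with the same $\alpha$, and $\eta>0$ is a constant which we decrease when
necessary.

{\bf Step 2}: \emph{Two terms dominate.}
Let $\nu_0$ be the exponent of the largest term of $r$ at $\rho+1$. By
\eqref{eq:lower} it is acute to $\alpha$, and $|\nu_0|$ lies between two
constant multiples of $h/\rho$. The same bounds hold for the absolute value of
its frequency $\kappa$.

The points of $\mathcal L$ with frequency $\kappa$ form a set
$\kappa\mathcal L_1$, where $\mathcal L_1$ is a fixed finite set. It contains
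the exponents of $r_\kappa e^{\kappa s}$. Let
$\mathcal M\subset\mathbb R\alpha$ be its set of differences. The logarithms of
the sizes of the terms with exponents in $\kappa\mathcal L_1$ are affine
functions of the parameter, and their slopes differ by at least a constant times
$h/\rho$. The same is true for $\mathcal M$.

Fix $\epsilon>0$ with $c+2K\epsilon<1$. Then there is a point of
$[\rho+1,(1+\epsilon)\rho]$ at which, within each of the two families, any two
non-zero sizes differ by a factor at least $e^{\eta h}$. We take all norms at
this point. Let $c_\nu e^\nu$ be the largest term of $r_\kappa e^{\kappa s}$
and let $B$ be its size. Put $A=\|u\|$ and $B'=\|r\|$.

The size of the term with exponent $\nu_0$ has increased since $\rho+1$, and
$\|r\|$ has grown at most by a factor $Ce^{K\epsilon h}$. So $B\ge e^{h/4}$,
$\nu$ is acute to $\alpha$, and $B'\lesssim e^{K\epsilon h}B$. With
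\eqref{eq:upper} this gives
\begin{equation}\label{eq:margin}
 B\le B'\le e^{-\eta h}A,\qquad B'^2\le e^{-\eta h}AB .
\end{equation}
Now \eqref{eq:second} shows that the terms of $U$, and hence of $u$, with
exponents outside $\mathcal M$ have total size $\lesssim e^{-\eta h}A$. By the
choice of the point, one exponent $\mu\in\mathcal M$ dominates the rest. It is a
positive multiple of $\alpha$, and
\begin{equation}\label{eq:two}
 \|u-c_\mu e^\mu\|\le e^{-\eta h}A,\qquad
 \|r_\kappa e^{\kappa s}-c_\nu e^\nu\|\le e^{-\eta h}B .
\end{equation}
The vectors $\mu/|\kappa|$ and $\nu/|\kappa|$ take finitely many values. We
may assume that they are constant, say $\bar\mu$ and $\bar\nu$.

{\bf Step 3}: \emph{Passage to the limit.}
Let $Q_j^0$ and $Q_j^\kappa$ be the parts of $Q_j$ of frequency $0$ and
$\kappa$. Induction with \eqref{eq:rec} gives $\|Q_j\|\lesssim A^j$ and
$\|Q_j-Q_j^0\|\lesssim A^{j-1}B'$. It then gives
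\begin{align*}
 Q_j^0&=q_j(\xi)(c_\mu e^\mu)^j+O(e^{-\eta h}A^j),\\
 Q_j^\kappa&=q_j'(\xi)(c_\mu e^\mu)^{j-1}c_\nu e^\nu
    +O(e^{-\eta h}A^{j-1}B)
\end{align*}
with polynomials $q_j$ and $q_j'$, where $q_0=f$, $q_0'=0$ and
\begin{align*}
 2j\la\bar\mu,\xi\ra q_j&=\p_{\bar\mu}q_{j-1}+o(1),\\
 2\la(j-1)\bar\mu+\bar\nu,\xi\ra q_j'
   &=\p_{\bar\mu}q_{j-1}'+\p_{\bar\nu}q_{j-1}+o(1).
\end{align*}
Indeed, an omitted term contains an error from \eqref{eq:two}, or has two
factors depending on $s$, or lacks a factor $A$. The last happens for the terms
with $\hbar$ and for the fixed coefficients $Q_{j,0}$, $j\ge1$. All of these are
negligible by \eqref{eq:margin}.

So $q_j$ and $q_j'$ converge, and they vanish for $2j>N$. Their limits define
$Q^0=\sum q_je^{j\bar\mu}$ and $Y=\sum q_j'e^{(j-1)\bar\mu+\bar\nu}$. With
$P^0=\xi^2+e^{\bar\mu}$ these satisfy the Poisson relations
\[
 \{P^0,Q^0\}=0,\qquad \{P^0,Y\}+\{e^{\bar\nu},Q^0\}=0 .
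\]
Lemma~\ref{lem:model} i) and ii) give
$-\la\bar\nu,\bar\mu^\vee\ra\ge0$. This is a contradiction, because $\bar\nu$
is acute to $\bar\mu$.
\end{proof}

Given an exponent $\mu$ of $E$, we call $\la\nu,\mu\ra/\la\mu,\mu\ra$ the
\emph{level} of $\nu$.

\begin{prop}\label{prop:level}
Let $\Pi$ be an oblique plane containing $\mu$, and suppose that all other
exponents of $R_\Pi$ have level less than $1$. Then all their levels lie in
$\frac12\Z$, and those oblique to $\mu$ have negative level.
\end{prop}
\begin{proof}
After a translation we may assume $c_\mu=1$. Write $r=r^\perp(s)+r^o$, where
the exponents of $r^o$ are oblique to $\mu$, and let $\ell_0\ne0$ be their
highest level. We grade symbols by the degree introduced before
Lemma~\ref{lem:model}. By Proposition~\ref{prop:finite}, \eqref{eq:tail} and
\eqref{eq:rec}, $R_\Pi$ and $Q$ have only finitely many components above any
given degree.

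The top component of $P$ is $P^0$. The Poisson bracket has degree $-\frac12$,
and the corrections with $\hbar$ are lower by positive integers. So by
Lemma~\ref{lem:model}~i) the top component of $Q$ is $Q^0=F(L_0,\xi_s)$. It has
degree $N/2$ and principal symbol $f$.

Put $L=\xi_t^2+u$, and let $\mathcal B$ be the span of the elements
$L^{\star i}\xi_s^jh(s)$. It is stable under the bracket with $P-r^o$. For any
decomposition $Q=Q_{\mathcal B}+Y$ with $Q_{\mathcal B}\in\mathcal B$ we
therefore have
\begin{equation}\label{eq:modB}
 \{P,Y\}+\{r^o,Q_{\mathcal B}\}\in\mathcal B .
\end{equation}
Put $d=N/2-1+\ell_0$ and start with $Q_{\mathcal B}=0$. As long as
$\deg Y>d$, the top component of $Y$ lies in $\mathcal B_0$ by
Lemma~\ref{lem:model}~i), and we can absorb it into $Q_{\mathcal B}$. After
finitely many steps $\deg Y\le d$. The component of degree $d+\frac12$ in
\eqref{eq:modB} is then \eqref{eq:lin} for each term of $r^o$ of level
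$\ell_0$. Hence $k=-2\ell_0$ is a positive integer.

Suppose that some level is not in $\frac12\Z$. Let $\epsilon>0$ be the least
number outside $\frac12\Z$ such that $u$ has a term of level $1-\epsilon$ or
$r^o$ has a term of level $\ell_0-\epsilon$. Define the \emph{depth} of a
component of $P$, $r^o$, $Q_{\mathcal B}$, $Y$ or \eqref{eq:modB} as the amount
by which its degree is less than $1$, $\ell_0$, $N/2$, $d$ or $d+\frac12$
respectively.

In $P$, $r^o$ and $\mathcal B$, all depths less than $\epsilon$ lie in
$\frac12\Z$. The same is then true for $Y$, since its highest exceptional
component would Poisson commute with $P^0$. Consequently no component of depth
strictly between $0$ and $\epsilon$, and no correction with $\hbar$,
contributes to depth $\epsilon$ in \eqref{eq:modB}. Let
$bz^{2\epsilon-2}$ be the term of $u$ of level $1-\epsilon$. The component of
depth $\epsilon$ of an element of $\mathcal B$ is the first variation of its
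component of depth $0$ under $L_0\mapsto L_0+\sigma bz^{2\epsilon-2}$.

Thus, for every frequency $\kappa$, the components of depth $0$ and $\epsilon$
of \eqref{eq:modB} form the equation of Lemma~\ref{lem:model}~iii). Here
$a_0z^k$ and $a_1z^{k+2\epsilon}$ are the terms of $r_\kappa$ of level $\ell_0$
and $\ell_0-\epsilon$. So $a_1=0$ for all $\kappa$. Since $a_0\ne0$ for some
$\kappa$, also $b=0$. This contradicts the choice of $\epsilon$.
\end{proof}

\begin{cor}\label{cor:toda}
Exponents of $E$ on different rays are never acute. If $\mu$ is the longest
exponent of $E$ on its ray, then the only other one that can occur on this ray
is $\mu/2$, and $R$ is invariant under the translation by $2\pi\ii\mu^\vee$.
\end{cor}
\begin{proof}
If there is an acute pair, let $\mu$ be the longest exponent which belongs to
such a pair. By this choice and \eqref{eq:tail}, all other exponents of $R$ have
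level less than $1$. Proposition~\ref{prop:level} then gives a contradiction.
So that proposition applies to the longest exponent $\mu$ on any ray and to
every oblique plane containing it. Hence $\la\nu,\mu^\vee\ra\in\Z$ for all
exponents $\nu$ of $R$, which gives the remaining claims.
\end{proof}

\section{Classification}\label{sec:class}
\begin{defn}\label{def:diagram}
A \emph{marked diagram} consists of the following data.

i) Affine functions $\beta_i$ $(i\in I)$ on $V_\C$ with real gradients spanning
$V$, such that $a_{ij}=\la\beta_j,\beta_i^\vee\ra$ is an indecomposable Cartan
matrix of finite or affine type. In the affine case the null root $\delta$ is a
constant function.

ii) A subset $J\subset I$ which is not joined to $I\setminus J$ by a simple
edge, that is, an edge with $a_{ij}=a_{ji}=-1$. If $J=I$ is affine, we require
$\re\delta<0$.

iii) Complex numbers $A_i$ and $B_i$. We require $A_i\ne0$ for $i\notin J$,
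and $A_i=A_j$ if $i,j\in J$ are joined by a simple edge. Moreover $B_i=0$ unless
$a_{ji}$ is even for all $j$.

Its \emph{potential} is \eqref{eq:R}, where $(A_\beta,B_\beta)=(A_j,B_j)$ for
$\beta\in W_J\beta_j$. It is a series as in \eqref{eq:P} on the domain
$\re\beta_j<0$ $(j\in J)$.
\end{defn}

Recall that two nodes are conjugate under the Weyl group if and only if they are
connected by a chain of simple edges. So $J$ is a union of conjugacy classes.

\begin{thm}\label{thm:main}
Let $n\ge2$.

{\rm i)} Suppose that $R$ is irreducible and $P$ is completely integrable. In
the quantum case suppose also that $P$ is not resonant. Then $R$ is, up to an
additive constant, the potential of a marked diagram.

{\rm ii)} The potential of every marked diagram is completely integrable, both
in the classical and in the quantum case.
\end{thm}

The potentials fall into four kinds.

(Ellip) $J=I$ is affine. Summing over the translates by $\delta$ gives
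Weierstrass functions. These are the twisted and untwisted elliptic
Calogero--Moser potentials, the Inozemtsev potential, and the special elliptic
potential of type $B_2$ in \cite{OO}.

(Trig) $J=I$ is finite. These are the Heckman--Opdam potentials.

(Toda) $J=\emptyset$. These are the Toda chains of \cite{Bo} and \cite{KT}.

(Mixed) All other cases. For $C_n^{(1)}$, the proper subsets $J$, the empty one
included, give the five series of \cite{O1} with boundary terms. Each of
$F_4^{(1)}$, $E_6^{(2)}$, $G_2^{(1)}$ and $D_4^{(3)}$ gives two mixed families.
For instance, $G_2^{(1)}$ with the long nodes marked gives
\[
 A\sum_{i<j}\sinh^{-2}\tfrac12(x_i-x_j)+A'(e^{x_1}+e^{x_2}+e^{x_3})
 \qquad\text{on the plane }x_1+x_2+x_3=0 .
\]

For part ii) we use the following case of the main theorem of Etingof, Felder,
Ma and Veselov \cite{EFMV}. Let $W$ be an irreducible finite reflection group of
$V$ which preserves a lattice $\Gamma\subset V_\C$ of rank $2n$. Let $R$ be the
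$W\ltimes\Gamma$-invariant sum of Weierstrass functions which has double poles,
with arbitrary invariant coefficients, along the mirrors of $W\ltimes\Gamma$.
Then, in both the classical and the quantum case, $P$ lies in a commutative
algebra of $\Gamma$-periodic integrals. These integrals are holomorphic off the
mirrors, and their principal symbols span $\C[\xi]^W$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
i) We apply Proposition~\ref{prop:global}. If $W_J$ is infinite, put $I=J$.
Otherwise we add one node $\beta_i$ for each ray in the closure of $\Omega$,
namely the longest exponent of $E$ on that ray. Every ray is $W_J$-conjugate to
exactly one of these. By Proposition~\ref{prop:finite} and
Corollary~\ref{cor:toda}, $R$ has the form \eqref{eq:R} up to a constant.

Distinct nodes have non-positive inner products. This follows from
Proposition~\ref{prop:global}~i) for two nodes of $J$, from
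$\beta_i\in\overline\Omega$ for $j\in J$ and $i\notin J$, and from
Corollary~\ref{cor:toda} for two nodes outside $J$.

For every $j\in I$, the potential is invariant under the translation by
$2\pi\ii\beta_j^\vee$. This translation preserves the poles over each wall
together with their coefficients, and it preserves $E$. Hence $a_{ji}\in\Z$,
and $a_{ji}$ is even if $B_i\ne0$.

Since $R$ is irreducible, the nodes span $V$ and their diagram is connected.
Its Gram matrix is positive semidefinite, so it is of finite or affine type
\cite[Chapter~4]{K}. If $j\in J$ and $i\notin J$ were joined by a simple edge,
then $\beta_i$ and its reflection $\beta_i+\beta_j$ would be acute exponents of
$E$. This is excluded by Corollary~\ref{cor:toda}. Finally, the condition on the
$A_j$ for $j\in J$ follows from the $W_J$-invariance.

ii) {\bf Case 1}: \emph{$J=I$ is affine.}
The potential is invariant under $W_I=W\ltimes\delta M$, where $M$ is a lattice
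in $V$. By Definition~\ref{def:diagram}~iii) it is also invariant under the
translations in $2\pi\ii\sum\Z\beta_i^\vee$. Since $\re\delta\ne0$, all these
translations generate a lattice $\Gamma$ of rank $2n$. The mirrors of
$W\ltimes\Gamma$ include the poles and do not meet the domain
$\re\beta_i<0$ $(i\in I)$. So the theorem quoted above applies.

{\bf Case 2}: \emph{$I$ is affine and $J\ne I$.}
Adding constants to the $\beta_i$, we may assume $A_i=1$ for $i\notin J$. Let
$R_T$ be the potential of Case~1 obtained by marking all nodes and replacing
\[
 (\beta_i,A_i,B_i)\quad\text{by}\quad
 \bigl(\beta_i-T,\ \tfrac14e^T,\ \tfrac14e^{T/2}B_i\bigr)
 \qquad(i\notin J).
\]
We claim that $R_T\to R$ as $T\to+\infty$, locally uniformly on the domain
$\re\beta_j<0$ $(j\in J)$.

For a positive real root $\beta$, let $k(\beta)$ be the sum of its coefficients
at the nodes outside $J$. The substitution replaces $\beta$ by
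$\beta-k(\beta)T$, and $\sinh^{-2}(w/2)=4e^w+O(e^{2w})$ as $\re w\to-\infty$.
So a root conjugate to a node of $J$ survives in the limit exactly when
$k(\beta)=0$, that is, when $\beta\in\Sigma_J^+$. Any other root has
$k(\beta)\ge1$, and it survives exactly when $k(\beta)=1$. It then contributes
$e^\beta+B_\beta e^{\beta/2}$. The remaining terms have a geometrically
decaying sum.

A surviving root of the second kind lies in $W_J\beta_i$ for some $i\notin J$.
To see this, take it of minimal height in its $W_J$-orbit. If it is not simple,
a simple reflection outside $J$ lowers its height. The result is a positive root
with $k=0$, which is conjugate to a node of $J$. This is a contradiction, and
the claim follows.

Let $\mathcal A^T_N$ be the space of integrals of order at most $N$ in the
commutative algebra of $R_T$. Its dimension is
$\dim\C[\xi]^W_{\le N}$. By Lemma~\ref{lem:basic}~i), the Fourier coefficient at
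$\mu=0$ embeds it in $\C[\xi]_{\le N}$. Choose a sequence $T\to\infty$ along
which these subspaces converge for every $N$. By the same lemma the
$\mathcal A_N^T$ converge to spaces of commuting integrals of $P$ of the same
dimensions. As in Lemma~\ref{lem:basic}~ii), these contain $n$ integrals with
algebraically independent principal symbols. One of them may be replaced by
$P$.

{\bf Case 3}: \emph{$I$ is finite.}
Make the substitution of Case~2, and adjoin the node $\beta_0=-\theta-2T$,
where $\theta$ is the highest root. Put $B_0=0$. Let $A_0$ be the coefficient of
a node joined to $\beta_0$ by a simple edge, or $0$ if there is none. The
condition on the $B_i$ is preserved, since $B_i\ne0$ occurs only at the long
node of $C_n$, which is orthogonal to $\theta$. The roots which involve
$\beta_0$ contribute $O(e^{-T/2})$. The argument of Case~2 now applies.
\end{proof}

An arbitrary potential is an orthogonal sum of irreducible ones and a constant.
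By Lemma~\ref{lem:basic}~iii), Theorem~\ref{thm:main} applies to each summand in
at least two variables. It therefore describes all completely integrable systems
\eqref{eq:P} which are not resonant.

\begin{cor}\label{cor:quant}
For a series $R$ as in \eqref{eq:P} the following conditions are equivalent.

{\rm i)} The Hamiltonian $\xi^2+R$ is completely integrable.

{\rm ii)} The operator $\sum\p^2/\p x_j^2+cR$ is completely integrable for
every $c\in\C$.

{\rm iii)} This operator is completely integrable for uncountably many $c$.
\end{cor}
\begin{proof}
The potentials of marked diagrams are stable under multiplication by non-zero
constants. By Proposition~\ref{prop:pole}, an irreducible summand in at least
two variables is resonant for only countably many $c$. So the claim follows from
Theorem~\ref{thm:main}.
\end{proof}

Extending the terminology of \cite{O1}, we say that $R$ has a \emph{regular
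singularity} at infinity if its exponents lie in a closed convex cone which
contains no line.

\begin{cor}\label{cor:reg}
Under the assumptions of Theorem~\ref{thm:main}~{\rm i)}, $R$ has a regular
singularity at infinity if and only if its diagram is of finite type. Its
expansions over all chambers have this property if and only if the diagram is of
finite type. They all tend to a constant at infinity, away from the walls, if
and only if $R$ is a Heckman--Opdam potential.
\end{cor}
\begin{proof}
The exponents are positive multiples of positive roots, and a positive multiple
of every $\beta_i$ occurs. So they generate the same cone as the gradients of
the nodes. This cone contains a line exactly in the affine case. The expansions
over the other chambers are the $W_J$-images of this one. For a finite diagram
$S$ tends to $0$ inside each chamber, so the last condition says that $E$ is
constant, that is, $J=I$.
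\end{proof}

\begin{rem}
The last statement of Corollary~\ref{cor:reg} characterizes the Heckman--Opdam
systems of all types with non-resonant parameters, without any root system in
the hypothesis. For the classical types it should be compared with the final
remark of \cite{O1}. There the special form of the quartic integral makes it
possible to include the resonant parameters as well.
\end{rem}

\end{document}
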